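\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[colorlinks,linkcolor=magenta,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ep}{\varepsilon}
\newcommand{\tl}{\tilde{O}}
\newcommand{\sdo}{\textnormal{\textsc{Sdo}}}
\newcommand{\ado}{\textnormal{\textsc{Do}}}
\newcommand{\qu}{\textnormal{\textsc{Query}}}
\newcommand{\live}{\textnormal{\textsc{Live}}}
\newcommand{\first}{\textnormal{\textsc{First}}}
\newcommand{\last}{\textnormal{\textsc{End}}}
\newcommand{\step}{\textnormal{\textsc{Step}}}

\title{Approximate Single Source Multiple Fault Tolerant\\ Distance Oracle in Near-Linear Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

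\begin{document}
\maketitle

\begin{abstract}
Let $G$ be an undirected graph with $n$ vertices, $m$ edges, weights in $[1,W]$ and a source $s$. For every constant $f$, we construct an oracle that takes a vertex $t$ and a set $F$ of at most $f$ faulty edges and vertices, and reports the distance from $s$ to $t$ in $G-F$ within a factor of $1+\ep$. The oracle occupies $\tl(n)$ space,\footnote{$\tl$ hides factors polynomial in $\log(nW)$ and $1/\ep$, with exponents that may depend on $f$.} is built in $\tl(m)$ time, and answers a query in $O(\log(2/\ep)\log n\log\log (nW))$ time.

For this approximation and more than one fault, the only subquadratic oracle known so far was that of Das and Gupta (ESA 2026), which tolerates two edge faults in $\tl(n\sqrt n)$ space. They asked about three faults, about $f$ faults, and about efficient preprocessing. Our result answers all three questions. It also gives a subgraph with $\tl(n)$ edges, and labels of size $\tl(1)$, with the same approximation guarantee.
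\end{abstract}

\section{Introduction}

A server or a depot needs to know how far it is from every other point of its network. One shortest path tree holds this information in linear space, but only as long as nothing breaks. When a few links or nodes go down, we would like to learn the new distances without searching the network again. Formally, we preprocess a weighted graph $G=(V,E)$ with a source $s$ so as to support the following operation, where $F\subseteq V\cup E$ has at most $f$ elements.
\begin{center}
$\qu(t,F)$: report the distance from $s$ to $t$ in $G-F$.
\end{center}
We borrow two abbreviations from Das and Gupta~\cite{DG26}.
\begin{itemize}[noitemsep]
\item $\sdo(f)$ is a data structure, or \emph{oracle}, for the above query.
\item $\ado(f)$ is its all-pairs version, in which the source is part of the query.
\end{itemize}
An oracle is \emph{$\alpha$-approximate} if each answer lies between the true distance and $\alpha$ times that distance.

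One fault is well understood. Baswana and Khanna~\cite{BK13} gave a $(1+\ep)$-approximate $\sdo(1)$ of near-linear size for unweighted graphs. Baswana, Choudhary, Hussain and Roditty~\cite{BCHR20} obtained one for weighted directed graphs, and Harada, Kitamura, Izumi and Masuzawa~\cite{HKIM24} showed how to build such an oracle in near-linear time.

For several faults, one has had to give up either accuracy or space. Bil\`o, Gual\`a, Leucci and Proietti~\cite{BGLP16} handle $f$ edge faults in near-linear space, with approximation $2f+1$. Approximation $1+\ep$ follows from the all-pairs oracles of Chechik, Cohen, Fiat and Kaplan~\cite{CCFK17} for edge faults and of Duan, Gu and Ren~\cite{DGR21} for vertex faults, but these take at least quadratic space. Das and Gupta~\cite{DG26} recently went below quadratic space for two edge faults. Their oracle has size $O(n\sqrt n\log_{1+\ep}^4 nW)$ and query time $O(\log_{1+\ep}^{41}nW)$. They explain why their method stops at two faults, and they ask for $o(n^2)$ space with three or more faults and for efficient preprocessing. Table~\ref{tab} compares these results with ours.

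\begin{table}[ht]
\centering
\begin{tabular}{llllll}
\toprule
Oracle & Space & Query & Approx. & Faults & Ref.\\
\midrule
$\sdo(1)$ & $\tl(n)$ & $\tl(1)$ & $1+\ep$ & edge or vertex & \cite{BCHR20,HKIM24}\\
$\sdo(f)$ & $\tl(n)$ & $\tl(1)$ & $2f+1$ & edges & \cite{BGLP16}\\
$\ado(f)$ & $\tl(n^2)$ & $\tl(1)$ & $1+\ep$ & edges & \cite{CCFK17}\\
$\ado(f)$ & $\tl(n^{2+1/c})$ & $\tl(1)$ & $1+\ep$ & vertices & \cite{DGR21}\\
$\ado(f)$ & $\tl(n^{1+1/c})$ & $\tl(n^{1/c})$ & $O(c^6)$ & vertices & \cite{Lon26}\\
$\sdo(2)$ & $\tl(n\sqrt n)$ & $\tl(1)$ & $1+O(\ep)$ & edges & \cite{DG26}\\
$\sdo(f)$ & $\tl(n)$ & $\tl(1)$ & $1+\ep$ & edges and vertices & Theorem~\ref{thm:main}\\
\bottomrule
\end{tabular}
\caption{Oracles for undirected weighted graphs. Here $f$ and $c$ are arbitrary constants.}
\label{tab}
\end{table}

\subsection{Our Result}

Throughout the paper, $\Gamma$ stands for a quantity of the form $(f\ep^{-1}\log n)^{O(f)}\cdot\log(nW)$.

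\begin{theorem}\label{thm:main}
Let $G$ be an undirected graph with weights in $[1,W]$ and a source $s$, and let $f\ge1$ and $0<\ep\le1$.\footnote{We assume $W\le 2^n$ to shorten one union bound. For larger $W$, all bounds grow by a factor of at most $O(\log\log W)$.} There is a $(1+\ep)$-approximate $\sdo(f)$ for edge and vertex faults with size $n\Gamma$ and query time
\[
O\bigl(f^3\log(2f/\ep)\,\log n\,\log\log(nW)\bigr).
\]
A randomized algorithm builds it in time $m\Gamma$. With probability at least $1-1/n$, the resulting oracle is correct on all queries simultaneously.
\end{theorem}

For constant $f$ and $\ep$, the space, the preprocessing time and the query time are all optimal up to polylogarithmic factors. For $f=2$, the space is smaller than in~\cite{DG26} by a factor of $\sqrt n$, up to such factors, and the query is faster. For constant $\ep$ and polynomial $W$, the space remains $n^{1+o(1)}$ for all $f=o(\log n/\log\log n)$. Some exponential dependence on $f$ is necessary (Lemma~\ref{lem:lower}).

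\begin{corollary}\label{cor:main}
In the setting of Theorem~\ref{thm:main}, the following exist.
\begin{enumerate}[label=(\alph*),noitemsep]
\item A subgraph $G^*$ with $n\Gamma$ edges such that, for all $t$ and all $|F|\le f$, the distance from $s$ to $t$ in $G^*-F$ is at most $1+\ep$ times that in $G-F$.
\item Labels of $\Gamma$ words for the vertices and edges, such that a $(1+\ep)$-approximate answer to $\qu(t,F)$ can be computed from the labels of $t$ and of the elements of $F$ alone.
\item A $(1+\ep)$-approximate $\ado(f)$ for edge and vertex faults, with size $n^2\Gamma$ and the query time of Theorem~\ref{thm:main}.
\end{enumerate}
\end{corollary}

Near-linear subgraphs as in (a) were known with approximation $1+\ep$ for one fault~\cite{BGLP14}, and with approximation $2f+1$ for $f$ edge faults~\cite{BGLP16}. For constant $f$, part (c) removes the factor $n^{1/c}$ from the space of~\cite{DGR21}.

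\subsection{Related Work}

Dey and Gupta~\cite{DeyG24} gave an exact $\ado(f)$ for a constant number of edge faults in near-quadratic space. All-pairs oracles of subquadratic size have larger approximation. Bil\`o et al.~\cite{BCC24} achieve $3+\ep$ in unweighted graphs. In space $\tl(n^{1+1/c})$, Haeupler, Long, Roeyskoe and Saranurak~\cite{HLRS26} achieve $O(c^4)$ for edge faults and Long~\cite{Lon26} achieves $O(c^6)$ for vertex faults. Unlike ours, these last two oracles depend polynomially on $f$.

Several of our ingredients have earlier sources. Paying the diameter of a tree for each fragment that the faults leave of it goes back to Chechik, Langberg, Peleg and Roditty~\cite{CLPR12}. Duan and Pettie~\cite{DP20} represent such fragments by intervals of an Euler tour. Deleting a random set that contains the faults and misses a given path is due to Weimann and Yuster~\cite{WY13}, and Karthik and Parter~\cite{KP21} do this by hashing. Heavy paths~\cite{ST83} were used for one and two vertex faults in~\cite{BK13,PP22}. Duan, Gu and Ren~\cite{DGR21} delete only the high-level vertices of a faulty region, as we do, with a different notion of level. Finally, our sorted lists generalize the detour children of~\cite{DG26}, which record the earliest detour of each rounded length.

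\section{Preliminaries}

We assume that $G$ is simple and connected and that $n\ge4$. We write $w(e)$ for the weight of an edge, $|P|$ for the weight of a walk, and $d_H(u,v)$ for the distance in a graph $H$. This distance is $\infty$ if $H$ has no path from $u$ to $v$, in particular if $u$ or $v$ is not in $H$. Logarithms are binary and $[q]=\{1,\dots,q\}$. Space is counted in words, each of which holds a distance or an address. Queries with $t=s$, $s\in F$ or $t\in F$ are trivial, and we exclude them.

We use the standard random partition into clusters of small diameter (see Bartal~\cite{Bar96}). Appendix~\ref{app:partition} recalls the proof.

\begin{lemma}\label{lem:partition}
Let $G'$ be a subgraph of $G$, let $\Delta>0$, and put $\beta=8\ln n$. In $O(m\log n)$ time we can sample a partition of $V(G')$ into \emph{clusters}, each with a rooted spanning tree in $G'$ of diameter at most $\Delta$, such that each edge $e$ of $G'$ joins two different clusters with probability at most $\beta w(e)/\Delta$.
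\end{lemma}

\begin{definition}[Light depth and core]
In a rooted tree, every non-leaf vertex marks the edge to one child with the largest subtree as \emph{heavy}. All other edges are \emph{light}. The \emph{light depth} of a vertex is the number of light edges on its path to the root; it is at most $\log n$. The \emph{$\ell$-core} is the subtree formed by the vertices of light depth at most $\ell$.
\end{definition}

The \emph{Euler tour} of a rooted tree with $a$ vertices is the walk made by a depth-first traversal. It has $2a-1$ \emph{positions} and traverses every edge twice. A vertex with $j$ children occupies $j+1$ positions. A vertex of light depth exactly $\ell$ has at most one child in the $\ell$-core, so it occupies at most two positions of the tour of that core.

The next lemma finds, for each vertex, an early source that is close to it. It is a variant of offline incremental shortest paths, and the divide and conquer behind it follows Bernstein~\cite{Ber10} and G\'orkiewicz and Karczmarz~\cite{GK25}. We prove the form that we need in Appendix~\ref{app:first}.

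\begin{lemma}\label{lem:first}
Let $H$ be a digraph with $O(n)$ vertices, $O(m)$ arcs and nonnegative weights. Let $z_1,\dots,z_M$ be a list of $M\le 6n$ vertices, possibly with repetitions. Let $b\ge0$ be an integer and let $\Delta>0$. In $O((b+1)m\log^3n)$ time we can compute a subgraph $H'$ with $O((b+1)n\log^2n)$ arcs and, for each vertex $y$, an index $\iota(y)\in[M]\cup\{\infty\}$ such that:
\begin{enumerate}[label=(\roman*),noitemsep]
\item if $\iota(y)<\infty$, then $d_{H'}(z_{\iota(y)},y)\le(b+1)\Delta$;
\item if $d_H(z_i,y)\le b\Delta$, then $\iota(y)\le i$.
\end{enumerate}
\end{lemma}

\section{Overview}

Let $P$ be a shortest path from $s$ to $t$ in $G-F$, of weight about $D$. When $P$ passes near a fault, the oracle of~\cite{CCFK17} restarts from an endpoint of that fault, and this requires a structure for every pair of vertices. The oracle of~\cite{DG26} avoids the restart by storing the detour that leaves a short segment as early as possible. With three faults, $P$ can enter a segment between two of them, and then the earliest detour may be out of reach.

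We begin by covering the faults with trees of diameter $\Delta=\Theta(\ep D/f)$. Suppose that the faults cut the Euler tours of these trees into $O(f)$ intervals. Travel inside an interval costs at most $\Delta$, which we can afford once per interval. So $P$ can be replaced by $O(f)$ subpaths that lead from one interval to another. With constant probability, these subpaths all lie in a fault-free graph that the query selects from $\tl(1)$ graphs prepared in advance. We split each interval at a dyadic point into two prefixes of fixed sequences, which we call \emph{rays}. There are only $O(n\log n)$ such prefixes. However, we cannot store a distance for every pair of them.

Our main idea is to arrange that \emph{the vertices known to be reached always form a prefix of a precomputed list}. Then one stored number per ray prefix suffices, namely the first index in the list from which that prefix is within a given distance. To continue, we sort the rays by their own first indices and concatenate them into a new list. If the query reaches a ray $R$, it also reaches a vertex of every undamaged ray placed before $R$, and hence all of that ray. A random coloring keeps damaged rays other than $R$ out of the list. So the query again knows a reached prefix. It takes $O(f)$ such steps, each with $\tl(1)$ choices of distance and color, and therefore $\tl(1)$ lists serve all queries.

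It remains to obtain $O(f)$ intervals, although a faulty vertex can have large degree in a tree. We take the fault of smallest light depth $\ell$ and use only the $\ell$-core of its tree. Every faulty vertex in this core has degree at most two there. We remove the core, partition the remaining graph afresh, and repeat. Each round disposes of a fault, so there are at most $f$ rounds.

Section~\ref{sec:warm} develops the lists, and Section~\ref{sec:build} adds the rounds.

\section{Warm-up: Crossing One Damaged Tour}\label{sec:warm}

In this section $\Delta>0$ and the positive integers $k,K,q$ are arbitrary.

\begin{definition}[Frame and link]
A \emph{frame} consists of a set of \emph{blocked} vertices, a set of \emph{banned} edges, and a family of \emph{tours} with at most $3n$ positions in total. Each tour is the Euler tour of a subtree of $G$ of diameter at most $\Delta$. A \emph{link} is a walk in $G$, possibly a single vertex, with no banned edge and no blocked interior vertex. The frame \emph{fits} $F$ if every faulty vertex is blocked and every faulty edge is banned.
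\end{definition}

If the frame fits $F$, then every link whose two ends are not faulty lies in $G-F$.

\begin{definition}[Ray]
Number the positions of each tour from $0$. For $0\le h\le\lceil\log 2n\rceil$, a \emph{block of height $h$} is the set of positions of one tour that lie in an interval $[i2^h,(i+1)2^h)$ with $i$ an integer, provided this set is nonempty. A \emph{ray} is a block read forwards or backwards. Rays that differ in height or direction count as different. Each ray is given a number in $[q]$, and its \emph{color} is the pair formed by its height and this number.
\end{definition}

A ray is a walk in $G$. The rays of one height have total length at most $6n$, so there are $O(n\log n)$ ray prefixes in all.

\begin{definition}[Live part]
Given $F$, the \emph{live part} $\live(R)$ of a ray $R$ is its longest prefix that is a walk in $G-F$. The ray is \emph{damaged} if $\live(R)\ne R$. It is \emph{isolated} if no \emph{other} ray of its color is damaged.
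\end{definition}

A walk in a tree contains the tree path between any two of its vertices. Hence any two vertices of $\live(R)$ are joined by a tree path that avoids $F$ and has weight at most $\Delta$.

\subsection{Constructing the list tree}

We first encode links as walks in a digraph $H$. Each $v\in V$ has two copies $v^-$ and $v^+$ and an arc $v^-\to v^+$ of weight $0$. If $v$ is not blocked, we also add the arc $v^+\to v^-$ of weight $0$. Each edge $uv$ that is not banned gives arcs $u^-\to v^+$ and $v^-\to u^+$ of weight $w(uv)$. A link from $z$ to $y$ gives a walk of the same weight from $z^-$ to $y^+$, and conversely.

The \emph{list tree} of a frame has depth $k$, and its nodes are lists of at most $6n$ vertices. The root is the list $(s)$. For each node $Z=(z_1,\dots,z_M)$ of depth less than $k$ and each $b\in\{0,\dots,K\}$, we do the following.
\begin{enumerate}
\item Apply Lemma~\ref{lem:first} to $H$ and $z_1^-,\dots,z_M^-$. For every nonempty ray prefix $A$, store
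\[
\first_{Z,b}(A)=\min_{y\in A}\iota(y^+).
\]
\item For every color $c$, create a child $Z_{b,c}$ of $Z$. It is the concatenation of all rays $R$ of color $c$ in nondecreasing order of $\first_{Z,b}(R)$, with ties broken arbitrarily.
\item For every nonempty prefix $A$ of a ray of color $c$, store the index $\last_{Z,b}(A)$ at which $A$ ends in $Z_{b,c}$.
\end{enumerate}
Each pair $(Z,b)$ stores $O((n+q)\log n)$ words and takes $O((Km+q)\log^3n)$ time.

Let $G^*$ be the subgraph of $G$ formed by the edges of the tours and the edges underlying the subgraphs $H'$, taken over all list trees that we build. The query algorithm never reads $G^*$.

\subsection{One step of the query}

\begin{definition}[Certificate]
A \emph{certificate} is a triple $(Z,p,\lambda)$, where $Z=(z_1,\dots,z_M)$ is a node of the list tree, $p\le M$, and $\lambda\ge 0$ is its \emph{value}. It \emph{covers} the vertices $z_1,\dots,z_p$. It is \emph{valid} if $d_{G^*-F}(s,z_i)\le\lambda$ for all $i\le p$.
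\end{definition}

Let $\sigma=(Z,p,\lambda)$ be a certificate in which $Z$ has depth less than $k$. Let $R$ be a ray of color $c$ with nonempty live part, and let $0\le b\le K$. The operation $\step(\sigma,R,b)$ \emph{succeeds} if $\first_{Z,b}(\live(R))\le p$. In that case it returns the certificate
\[
\bigl(Z_{b,c},\ \last_{Z,b}(\live(R)),\ \lambda+(b+2)\Delta\bigr),
\]
which covers $\live(R)$. Once the length of $\live(R)$ is known, a step takes constant time.

\subsection{Property of a step}

\begin{lemma}\label{lem:step}
Suppose that the frame fits $F$ and that $R$ is isolated.
\begin{enumerate}[label=(\alph*),noitemsep]
\item If $\sigma$ is valid and $\step(\sigma,R,b)$ succeeds, then the certificate it returns is valid.
\item If a link of weight at most $b\Delta$ leads from a vertex covered by $\sigma$ to a vertex of $\live(R)$, then $\step(\sigma,R,b)$ succeeds.
\end{enumerate}
\end{lemma}

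\begin{proof}
(a) Let $v$ be covered by the new certificate. Then $v\in A$, where $A$ is either $\live(R)$ or a whole ray that precedes $R$ in $Z_{b,c}$. In the second case $A$ is undamaged because $R$ is isolated, and the sorting gives
\[
\first_{Z,b}(A)\le\first_{Z,b}(R)\le\first_{Z,b}(\live(R))\le p .
\]
So in both cases $A$ is the live part of a ray, and it contains a vertex $y$ with $i:=\iota(y^+)\le p$.

By Lemma~\ref{lem:first}(i), $G^*$ contains a link from $z_i$ to $y$ of weight at most $(b+1)\Delta$. The vertex $z_i$ is not faulty because $\sigma$ is valid, and $y$ is not faulty because it lies in a live part. As the frame fits $F$, the link lies in $G^*-F$. The tree path from $y$ to $v$ also lies in $G^*-F$. Therefore $d_{G^*-F}(s,v)\le\lambda+(b+1)\Delta+\Delta$.

(b) Let the link lead from $z_i$, with $i\le p$, to $y\in\live(R)$. By Lemma~\ref{lem:first}(ii), $\first_{Z,b}(\live(R))\le\iota(y^+)\le i\le p$.
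\end{proof}

\section{Extending our approach to \texorpdfstring{$f$}{f} faults}\label{sec:build}

Let $I=\lceil\log(nW)\rceil$. For each \emph{scale} $D=2^i$ with $0\le i\le I+1$, the oracle holds $\lceil(2f+4)\log n\rceil$ independent \emph{copies} of the structure described in this section. The parameters of a copy are
\[
k=6f+1,\qquad \Delta=\frac{\ep D}{12k},\qquad K=\Bigl\lceil\frac{12k}{\ep}\Bigr\rceil,\qquad q=\bigl\lceil 2f(9k+\beta K)\bigr\rceil .
\]
Thus $K\ge D/\Delta$ and $q=O(f^2\ep^{-1}\log n)$.

\subsection{Plans}

A \emph{plan} is a sequence of at most $f$ pairs $(c,\ell)$ with $c\in[q]$ and $\ell\in\{0,\dots,\lfloor\log n\rfloor\}$. We define a vertex set $X_\pi$ for every plan $\pi$. For the empty plan, $X_\pi=\emptyset$.

Suppose that $X_\pi$ is defined and $\pi$ has fewer than $f$ pairs. Using fresh randomness, we partition $G-X_\pi$ by Lemma~\ref{lem:partition} and give each cluster an independent uniform number in $[q]$. For the plan $\pi'$ obtained by appending $(c,\ell)$ to $\pi$, we \emph{remove} the $\ell$-cores of the trees of all clusters numbered $c$. That is, $X_{\pi'}$ consists of $X_\pi$ and the vertices of these cores.

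\subsection{Frames}

The tours of a plan $\pi$ are the Euler tours of all cores removed along $\pi$, together with a \emph{trivial tour} $(v)$ for each $v\in V$. The cores are vertex-disjoint, so there are at most $3n$ positions. Each ray of $\pi$ receives an independent uniform number in $[q]$.

Each copy also draws, independently, one function $\phi:E\to[q]$ from a universal family~\cite{CW79}. It takes $O(1)$ words, is evaluated in $O(1)$ time, and satisfies $\Pr[\phi(e)=\phi(e')]\le1/q$ for $e\ne e'$.

For every plan $\pi$ and every $\Phi\subseteq[q]$ with $|\Phi|\le f$, we define the frame $(\pi,\Phi)$ as follows.
\begin{itemize}[noitemsep]
\item Its tours and rays are those of $\pi$.
\item Its blocked vertices are those of $X_\pi$.
\item An edge $e$ is banned if it has an endpoint in $X_\pi$ and $\phi(e)\in\Phi$.
\end{itemize}
We build the list tree of every frame and index these trees by a trie. For each plan $\pi$, we also store the colors of its rays and a record for each vertex $v$. If $v\in X_\pi$, the record holds the name and length of the tour of its core, its parent in the core, and its first and last positions in the tour. Otherwise it holds the cluster number and light depth of $v$ in the partition of $G-X_\pi$, if one was drawn.

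\begin{lemma}\label{lem:size}
The oracle has size $n\Gamma$ and is built in time $m\Gamma$. The graph $G^*$ has at most $n\Gamma$ edges.
\end{lemma}

\begin{proof}
There are $O(f\log n\log(nW))$ copies. A copy has $(O(q\log n))^f$ plans and at most $(q+1)^f$ sets $\Phi$. A list tree has depth $k$ and branching $O(Kq\log n)$. Since $k=O(f)$ and $K,q=O(f^2\ep^{-1}\log n)$, there are $\Gamma$ pairs $(Z,b)$ in total. Each costs $O((n+q)\log n)$ words and $O((Km+q)\log^3n)$ time, and adds $O(Kn\log^2n)$ edges to $G^*$. The partitions, tours and records cost no more than this.
\end{proof}

\section{Query Algorithm}\label{sec:query}

\subsection{Querying one copy}

A copy processes $(t,F)$ in three parts.

\paragraph{Part 1: choosing the frame.}
The \emph{anchor} of a faulty vertex is the vertex itself. The anchor of a faulty edge is its endpoint with the smaller name. We start with the empty plan $\pi$. While some anchor lies outside $X_\pi$, we perform the following \emph{round}.
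\begin{quote}
Among the anchors outside $X_\pi$, take one whose light depth $\ell$ in the partition of $G-X_\pi$ is smallest, breaking ties by name. Let $C$ be its cluster and let $c$ be the number of $C$. Call the $\ell$-core of $C$ \emph{selected}, and append $(c,\ell)$ to $\pi$.
\end{quote}
Each round removes its chosen anchor, so there are at most $f$ rounds. We then set $\Phi=\{\phi(e):e\in F\cap E\}$. All anchors now lie in $X_\pi$, so the frame $(\pi,\Phi)$ fits $F$.

\paragraph{Part 2: finding the key rays.}
A \emph{break} is a position of a tour that holds a faulty vertex, or a traversal of a faulty edge by a tour.

\begin{lemma}\label{lem:key}
For the plan chosen in Part 1, the following hold.
\begin{enumerate}[label=(\alph*),noitemsep]
\item At most $6f$ rays of each height are damaged.
\item In the tour of each selected core, one can choose rays with nonempty live parts so that these live parts contain every non-faulty vertex of the core. The choice depends only on the core and $F$, and at most $6f$ rays are chosen in total.
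\end{enumerate}
\end{lemma}

\begin{proof}
Let $x$ be a faulty vertex, removed in a round that appends $(c,\ell)$. Its light depth in that round is at most $\ell$ because it lies in an $\ell$-core. It is at least $\ell$ by the choice of the anchor. So $x$ occupies at most two positions in the tour of its core. A faulty edge lies in at most one core and is traversed twice there. Hence the tours of the cores contain at most $2f$ breaks, and the trivial tours contain at most $f$ more. A break lies inside at most one block of each height, and a block gives two rays. This proves (a).

There are at most $f$ selected tours. Deleting their breaks leaves at most $3f$ maximal intervals of positions, and these contain every non-faulty vertex of the selected cores. Consider such an interval $[i,j]$. If $i=j$, we choose the forward ray of height $0$ at this position. Otherwise, the lowest block containing $i$ and $j$ has $i$ in its first half and $j$ in its second half. We choose the first half read backwards and the second half read forwards. By the maximality of $[i,j]$, the live parts of these two rays end at $i$ and at $j$, so their union is $[i,j]$. This proves (b).
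\end{proof}

The \emph{key rays} are the rays chosen in this proof, together with the forward ray $R_t$ of height $0$ in the trivial tour $(t)$. There are at most $k$ of them, and the proof identifies their live parts. If some key ray is not isolated, the copy returns $\infty$.

\paragraph{Part 3: searching over the key rays.}
We run a Dijkstra search whose \emph{items} are $s$ and the key rays. We write $\live(s)=\{s\}$. Initially the item $s$ holds the certificate $((s),1,0)$, and the other items hold none. Let $\lambda(u)$ be the value of the certificate held by item $u$, or $\infty$ if there is none.

While some unsettled item has finite value, we settle one of smallest value. Let $\sigma$ be its certificate. For each unsettled key ray $R$ such that $\step(\sigma,R,K)$ succeeds, we do the following.
\begin{enumerate}[noitemsep]
\item Find $b\in\{0,\dots,K\}$ such that $\step(\sigma,R,b)$ succeeds, and either $b=0$ or $\step(\sigma,R,b-1)$ fails.
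\item If the certificate returned for this $b$ has value less than $\lambda(R)$, give it to $R$.
\end{enumerate}
We find $b$ by a binary search that keeps a succeeding upper end and a failing lower end, initially $K$ and $-1$. This does not require success to be monotone in $b$. The list of the $j$-th settled ray has depth at most $j$, so the search never needs a node deeper than $k$. At the end, the copy returns $\lambda(R_t)$.

\subsection{Combining the copies}

Let $a_i$ be the smallest answer among the copies at scale $2^i$. We say that $i$ \emph{accepts} if $a_i\le2^{i+1}$, and that it \emph{rejects} otherwise. If $I$ rejects, then $\qu(t,F)$ returns $\infty$. Otherwise, the same kind of binary search finds an accepting $i\le I$ such that $i=0$ or $i-1$ rejects, and $\qu(t,F)$ returns $a_{i+1}$.

\subsection{Running Time}

\begin{lemma}\label{lem:time}
$\qu(t,F)$ takes $O(f^3\log(2f/\ep)\log n\log\log(nW))$ time.
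\end{lemma}

\begin{proof}
Part 1 reads $O(f)$ records per round. In Part 2, the records locate all breaks. Indeed, a faulty vertex occupies only its first and last positions in its core, and the edge from a vertex to its parent is traversed just before the first position and just after the last position of that vertex. After sorting the breaks, we find each key ray in constant time from the highest bit in which $i$ and $j$ differ. We test its isolation by comparing its color with those of the at most $6f$ damaged rays of its height. So Parts 1 and 2 take $O(f^2)$ time. Part 3 takes $O(k^2\log K)$ time. We query $O(f\log n)$ copies at each of $O(\log\log(nW))$ scales.
\end{proof}

\section{Correctness}

Fix a query $(t,F)$ and let $d=d_{G-F}(s,t)$. We show that a copy never underestimates $d$, and that a copy at a suitable scale is accurate with probability at least $1/2$.

\subsection{The answer is never too small}

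\begin{lemma}\label{lem:sound}
For every outcome of the random choices, every copy returns at least $d_{G^*-F}(s,t)\ge d$.
\end{lemma}

\begin{proof}
If the copy reaches Part 3, then its frame fits $F$ and all key rays are isolated. The initial certificate is valid. By Lemma~\ref{lem:step}(a), so are all later ones. Any certificate held by $R_t$ covers $t$.
\end{proof}

\subsection{A shortest path breaks into few links}

Consider a copy at a scale $D\ge d$, and fix a shortest path $P$ from $s$ to $t$ in $G-F$. A \emph{chain} is a sequence $Q_1,\dots,Q_r$ of edge-disjoint subpaths of $P$, in their order along $P$, such that:
\begin{itemize}[noitemsep]
\item $Q_1$ starts at $s$ and $Q_r$ ends at $t$;
\item for each $j<r$, the last vertex of $Q_j$ and the first vertex of $Q_{j+1}$ lie in the live part of one key ray.
\end{itemize}
An \emph{inner vertex} of the chain is an interior vertex of some $Q_j$.

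\begin{lemma}\label{lem:chain}
With probability at least $1/2$, all key rays are isolated and there is a chain of at most $k$ subpaths, each of which is a link of the chosen frame.
\end{lemma}

\begin{proof}
We start with the chain $(P)$ and update it along the rounds of Part 1. When a core is selected, we process its key rays one at a time. If $\live(R)$ contains no inner vertex, we do nothing for $R$. Otherwise, let $y\in Q_j$ and $z\in Q_{j'}$ be the first and last inner vertices that lie in $\live(R)$, in the order of $P$. We replace $Q_j,\dots,Q_{j'}$ by two subpaths: the part of $Q_j$ up to $y$, and the part of $Q_{j'}$ from $z$ onwards.

The result is a chain with at most one more subpath. It has no new inner vertex, and none of its inner vertices lies in $\live(R)$. By Lemma~\ref{lem:key}(b), the chain never has more than $6f+1=k$ subpaths. We now bound the probabilities of three bad events.

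\medskip\noindent\emph{An inner vertex is blocked.}
Consider a round, and let $\pi$ be the plan at its start. Condition on the partitions and cluster numbers used in the earlier rounds. These determine $\pi$ and the current chain, while the partition of $G-X_\pi$ and its numbers are still fresh. Suppose that no inner vertex lies in $X_\pi$, as is the case initially.

The inner vertices then form at most $k$ paths in $G-X_\pi$, of total weight at most $D$. By Lemma~\ref{lem:partition}, the expected number of clusters that they meet is at most $k+\beta D/\Delta\le k+\beta K$. The cluster $C$ chosen in this round depends on the partition and on $F$, but not on the cluster numbers. So the probability that a cluster other than $C$ contains an inner vertex and has the same number as $C$ is at most $(k+\beta K)/q$.

If there is no such cluster, then every inner vertex removed in this round lies in the selected core. It is not faulty, since it lies on $P$. By Lemma~\ref{lem:key}(b), it lies in the live part of a key ray of that core, so it is no longer inner after the update. Summing over at most $f$ rounds, the final chain has a blocked inner vertex with probability at most $f(k+\beta K)/q$.

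\medskip\noindent\emph{An edge of the chain is banned.}
Suppose that the final chain has no blocked inner vertex. Then only the first and last edges of each subpath can have a blocked endpoint. These are at most $2k$ edges, and none is in $F$. The plan and the chain are independent of $\phi$. So the probability that one of these edges has the same hash value as a faulty edge is at most $2kf/q$.

\medskip\noindent\emph{A key ray is not isolated.}
The plan, the key rays and the damaged rays are all determined without the numbers of the rays. By Lemma~\ref{lem:key}(a), a given key ray shares its color with another damaged ray with probability at most $6f/q$. Over all key rays, this gives at most $6kf/q$.

\medskip
The three bounds add up to $f(9k+\beta K)/q\le1/2$. If none of the three events occurs, the final chain is as required.
\end{proof}

\subsection{The search follows the links}

\begin{lemma}\label{lem:complete}
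A copy at a scale $D\ge d$ returns at most $d+\ep D/4$ with probability at least $1/2$.
\end{lemma}

\begin{proof}
Assume the conclusion of Lemma~\ref{lem:chain}, with chain $Q_1,\dots,Q_r$. There are items $u_0=s,u_1,\dots,u_r=R_t$ such that $Q_j$ is a link from $\live(u_{j-1})$ to $\live(u_j)$. We show by induction on $j\ge1$ that the final values satisfy
\begin{equation}\label{eq:relax}
\lambda(u_j)\le\lambda(u_{j-1})+|Q_j|+3\Delta .
\end{equation}
The value $\lambda(u_{j-1})$ is finite, so $u_{j-1}$ is settled at some point. Its certificate $\sigma$ covers $\live(u_{j-1})$. Steps increase values, so items are settled in nondecreasing order of value. Hence \eqref{eq:relax} holds if $u_j$ is settled no later than $u_{j-1}$.

Otherwise, let $b^*=\lceil|Q_j|/\Delta\rceil\le K$. By Lemma~\ref{lem:step}(b), $\step(\sigma,u_j,b)$ succeeds for every $b$ with $b^*\le b\le K$. The binary search therefore finds some $b\le b^*$. Since $(b^*+2)\Delta\le|Q_j|+3\Delta$, we obtain \eqref{eq:relax} again.

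The subpaths are edge-disjoint, so summing \eqref{eq:relax} gives $\lambda(R_t)\le|P|+3k\Delta=d+\ep D/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemmas~\ref{lem:size} and~\ref{lem:time} give the size and the running times. There are at most $n(n+m+1)^f\le n^{2f+1}$ queries and at most $n^2$ scales. For a fixed query and a fixed scale $D\ge d$, the probability that no copy meets the bound of Lemma~\ref{lem:complete} is at most $n^{-(2f+4)}$. So with probability at least $1-1/n$, all queries and all scales satisfy
\[
d\le2^i\ \Longrightarrow\ a_i\le d+\ep2^i/4 .
\]
Assume this. Then $d>2^i$ whenever $i$ rejects. By Lemma~\ref{lem:sound}, $d\le2^{i+1}$ whenever $i$ accepts.

If $I$ rejects, then $d>nW$, so $d=\infty$ and the answer is correct. Otherwise the index $i$ found by the query satisfies $2^{i-1}<d\le2^{i+1}$, where for $i=0$ we use $d\ge1$. Therefore
\[
d\le a_{i+1}\le d+\ep2^{i-1}\le(1+\ep)d .\qedhere
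\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Fix a successful outcome of the construction.

(a) By Lemma~\ref{lem:sound}, $d_{G^*-F}(s,t)$ is at most the answer of the oracle, which is at most $(1+\ep)d$. Lemma~\ref{lem:size} bounds the size of $G^*$.

(b) For each copy and each plan, we assign $O(1)$ positions to every $x\in V\cup E$, as follows.
\begin{itemize}[noitemsep]
\item A vertex receives the position of its trivial tour. If it lies in a core, it also receives both ends of that tour, its own first and last positions there, and the positions next to those.
\item An edge receives the positions assigned to its two endpoints.
\end{itemize}
The label of $x$ holds the parameters, the functions $\phi$, and the names and records of $x$ or of its endpoints. For each assigned position, it holds the colors of the $O(\log n)$ rays through that position. It also holds the entries $\first_{Z,b}$ and $\last_{Z,b}$ of the ray prefixes that end there, for all $\Phi$, $Z$ and $b$. This is $\Gamma$ words in total.

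Every damaged ray passes through a position assigned to a fault. The live part of every key ray ends at a position assigned to a fault or to $t$, because every selected core contains an anchor. A node of a list tree is named by its sequence of pairs $(b,c)$, and the query never reads the list itself. So the labels contain everything that the query reads.

(c) Build one oracle for each source.
\end{proof}

\section{Conclusion and Open Problems}

We have shown that, for a single source and approximation $1+\ep$, any constant number of edge and vertex faults costs only a polylogarithmic factor in space and in preprocessing time. The dependence of the space on $f$ cannot be made polynomial. This follows from the binary tree construction familiar from fault tolerant reachability~\cite{BCR16}.

\begin{lemma}\label{lem:lower}
Let $1\le f\le\log(n/4)$ and $\alpha<2$. Every $\alpha$-approximate $\sdo(f)$ needs at least $2^{f-1}n$ bits on some $n$-vertex graph with weights in $[1,4f]$, even if only edges fail.
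\end{lemma}

\begin{proof}
Take a complete binary tree of depth $f$ with unit weights, rooted at $s$. Call the other vertices targets; there are at least $n/2$ of them. Join each target to $s$ by an edge of weight $4f$. Add an arbitrary set of edges of weight $f$ between leaves and targets.

For a leaf $x$, let $F_x$ consist of the $f$ tree edges that branch off the path from $s$ to $x$. In $G-F_x$, a target $t$ is at distance $2f$ from $s$ if $xt$ is an edge, and at distance $4f$ otherwise. So the oracle determines the set of leaf--target edges, and there are at least $2^{2^{f-1}n}$ such sets.
\end{proof}

Several questions remain. Where between $2^f$ and $(f\ep^{-1}\log n)^{O(f)}$ does the true space overhead lie? Can the dependence on $W$ be removed, and can the near-linear construction be made deterministic? Finally, Lemma~\ref{lem:step} relies on traversing a live part in both directions, so our method does not apply to directed graphs.

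\appendix

\section{Proof of Lemma~\ref{lem:partition}}\label{app:partition}

Give each vertex $v$ an independent exponential radius $r_v$ with rate $\mu=4\ln n/\Delta$. Repeatedly take the remaining vertex $v$ with the smallest name. Its ball of radius $r_v$ in the remaining graph becomes a cluster, with a shortest path tree rooted at $v$, and is then deleted. With Dijkstra's algorithm, this takes $O(m\log n)$ time in total.

Consider an edge $xy$ and an iteration in which both ends remain, with $x$ at least as close to the center as $y$. Their distances from the center differ by at most $w(xy)$. By memorylessness, given that the ball contains $x$, it misses $y$ with probability at most $1-e^{-\mu w(xy)}\le\mu w(xy)$. The first ball that contains either end decides whether the edge is cut. So it is cut with probability at most $\mu w(xy)$.

Each radius exceeds $\Delta/2$ with probability $n^{-2}$. Hence all radii are at most $\Delta/2$ with probability at least $1/2$. We condition on this event by drawing each radius from the truncated distribution. Every tree now has diameter at most $\Delta$, and the probability of cutting an edge at most doubles. \qed

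\section{Proof of Lemma~\ref{lem:first}}\label{app:first}

The case $M=0$ is trivial. Otherwise, let $g=\lceil\log(M+1)\rceil$, $\delta=\Delta/g$ and $d_i(v)=\min_{j\le i}d_H(z_j,v)$. We compute estimates $L_i(v)$ for $0\le i\le M+1$. They take values in the set $S$ consisting of $\infty$ and the multiples of $\delta$ in $[0,(b+1)\Delta]$. We set $L_0\equiv\infty$ and $L_{M+1}\equiv0$, and make the call $(0,M+1)$ at depth $1$.

A call $(l,r)$ with $r-l\ge2$ computes $L_i$ for $i=\lfloor(l+r)/2\rfloor$, and then makes the calls $(l,i)$ and $(i,r)$. Such calls have depth at most $g$. A vertex $v$ is \emph{active} in the call if $L_l(v)>L_r(v)$. For an inactive vertex, we set $L_i(v)=L_l(v)$. For an active vertex $v$, let $x(v)$ be the least cost of a path to $v$ of one of two kinds.
\begin{itemize}[noitemsep]
\item The path starts at some $z_j$ with $j\le i$, and all its vertices are active. Its cost is its weight.
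\item The path starts at an inactive vertex $u$, and all its other vertices are active. Its cost is $L_l(u)$ plus its weight.
\end{itemize}
One run of Dijkstra's algorithm on the active vertices and their incident arcs computes $x$. We add the arcs of its shortest path forest to $H'$. Let $\bar x(v)$ be $x(v)$ rounded up to an element of $S$, and set
\[
L_i(v)=\min\bigl\{L_l(v),\ \max\{L_r(v),\bar x(v)\}\bigr\}.
\]
This keeps $L_i(v)$ nonincreasing in $i$. In particular, $L_l(v)=L_i(v)=L_r(v)$ for inactive $v$.

\paragraph{Witnesses.}
Every finite estimate $L_i(v)$ with $1\le i\le M$ has a \emph{witness} $j\le i$ such that $d_{H'}(z_j,v)\le L_i(v)$. Indeed, if $L_i(v)=L_l(v)$, we reuse the witness of $L_l(v)$. Otherwise $L_i(v)\ge x(v)$, and we look at the start of the forest path to $v$. It supplies either an index $j\le i$ or the witness of $L_l(u)$. We let $\iota(y)$ be the smallest witness of any of these estimates of $y$, or $\infty$ if there is none. This gives (i).

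\paragraph{Accuracy.}
We claim that if $L_i$ is computed at depth $a$ and $d_i(v)\le b\Delta$, then $L_i(v)\le d_i(v)+a\delta$. We use induction on $a$. Every vertex $u$ with $d_i(u)\le b\Delta$ satisfies
\begin{equation}\label{eq:right}
L_r(u)\le d_i(u)+(a-1)\delta .
\end{equation}
This is trivial if $r=M+1$. Otherwise it follows from the induction hypothesis and $d_r(u)\le d_i(u)$.

If $v$ is inactive, then \eqref{eq:right} proves the claim. If $v$ is active, take a path that realizes $d_i(v)$. If all its vertices are active, then $x(v)\le d_i(v)$. If not, its last inactive vertex $u$ has $L_l(u)=L_r(u)$, and \eqref{eq:right} applied to $u$ gives $x(v)\le d_i(v)+(a-1)\delta$. In both cases $x(v)\le(b+1)\Delta$, so rounding adds at most $\delta$. Together with \eqref{eq:right} applied to $v$, this proves the claim.

Consequently, if $d_H(z_i,y)\le b\Delta$, then $L_i(y)$ is finite and has a witness that is at most $i$. This gives (ii).

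\paragraph{Cost.}
The calls at one depth have intervals with disjoint interiors, and $L_i(v)$ is monotone in $i$. So a vertex is active in fewer than $|S|=O((b+1)\log n)$ calls per depth, and in $O((b+1)\log^2n)$ calls overall. Each such call spends $O((1+\deg v)\log n)$ time on $v$ and adds at most one arc into $v$ to $H'$.

An inactive vertex stays inactive, with the same estimate, in all subcalls. We can therefore keep $L_l$, $L_r$ and the witnesses in global arrays, changing and restoring only the entries of active vertices. We also precompute the first index of each vertex in the list. Summing over the vertices gives the stated time and the stated size of $H'$. \qed

\end{document}
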